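\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\DeclareFontEncoding{OT2}{}{}
\newcommand{\Sha}{{\mbox{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont Sh}}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\Kbar}{{\overline K}}
\newcommand{\hh}{{\hat h}}
\newcommand{\hF}{h_{\mathrm{Fal}}}
\newcommand{\tors}{{\mathrm{tors}}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Selhat}{{\widehat{\Sel}}}

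\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[A uniform Brauer-Manin obstruction]{A uniform Brauer-Manin obstruction for subvarieties of abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be any abelian variety over a global function field. We prove that for each $d$ there is one divisor $\mm$ such that a subscheme of $A$ defined by equations of degree at most $d$ and height at most $h$ has a rational point as soon as some rational point of $A$ satisfies the equations modulo $h\mm$. The linear growth in $h$ is optimal. It follows that Brauer classes of order $O(h)$ decide whether a coset-free subvariety has a rational point.
\end{abstract}

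\maketitle

\section{Introduction}

Except in Corollary~\ref{C:PV} and Section~\ref{S:other}, $K$ is the function field of a smooth projective geometrically integral curve $D$ over a finite field $\F_q$ of characteristic $p$. Let $K^s\subset\Kbar$ be separable and algebraic closures. We identify a place $v$ with its normalized valuation, and write $K_v$, $\OO_v$, $\F_v$ for the completion, its valuation ring and its residue field. Fix a set $\Omega$ of places of Dirichlet density $1$, and let $\A$ be the ring of ad\`eles indexed by $\Omega$.

Let $A\subseteq\PP^r_K$ be an abelian variety. Write $\overline{A(K)}$ for the closure of $A(K)$ in $A(\A)$, and $\Selhat=\varprojlim\Sel^n$ for the limit of the flat Selmer groups of $A$. Each $P\in\Selhat$ has components $P_v\in A(K_v)$.

Let $d$ and $h$ be positive integers. A subscheme $X\subseteq A$ of {\em type} $(d,h)$ is one given by a finite set of forms of degree at most $d$ and height at most $h$. Here the height of a form with coefficients $a_l$ is $-\sum_v\deg v\cdot\min_l v(a_l)$. Let $\mm=\sum m_vv$ be an effective divisor. A point $P$ {\em lies on $X$ modulo $\mm$} if $v(f(P_v))\ge m_v$ for each of the given forms $f$ and each $v$ in the support of $\mm$, where the coefficients of $f$ and the coordinates of $P_v$ are each scaled to have minimum valuation $0$. We say that $X$ is {\em coset-free} if $X_\Kbar$ contains no translate of a nonzero abelian subvariety.

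Scharaschkin \cite{Sch} related the set $X(\A)\cap\overline{A(K)}$ to the Brauer-Manin obstruction; see also \cite{St}. Poonen and Voloch conjectured that over function fields this set is the closure of $X(K)$ \cite[Conjecture~C]{PV}. They proved this, along with a version for $\Selhat$, when $X$ is coset-free, $A_\Kbar$ has no nonzero isotrivial quotient, and $A(K^s)[p^\infty]$ is finite \cite[Theorems B and D]{PV}. Later work treated certain subvarieties of isotrivial abelian varieties \cite{Su,CV1} and all nonisotrivial curves of genus at least $2$ \cite{CV2}. The closest result to ours is that of Creutz \cite{Cr}, who proved the conjecture for every $X$ when $A_\Kbar$ has no nonzero isotrivial quotient.

These theorems concern one $X$ at a time. When $X(K)$ is empty, they show by compactness that some congruence proves it empty, but they do not say how the places in that congruence, or its size, depend on $X$. We show that the places need not depend on $X$ at all, once $d$ is fixed, and we find the true order of the size. No hypothesis on $A$ is needed.

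\begin{theorem}\label{T:main}
For all $d,N\ge1$ there is an effective divisor $\mm$ supported in $\Omega$ with the following property. If $X\subseteq A$ is of type $(d,h)$, and $P\in\overline{A(K)}$ lies on $X$ modulo $h\mm$, then $P\in X(K)+N\overline{A(K)}$.
\end{theorem}

In particular, one finite set $S$ of places serves for all $X$ defined by forms of degree at most $d$, whatever their height: $X(K)$ is nonempty if and only if $\prod_{v\in S}X(K_v)$ meets the closure of $A(K)$ in $\prod_{v\in S}A(K_v)$.

\begin{theorem}\label{T:Selmer}
For all $d,N\ge1$ there is an effective divisor $\mm$ supported in $\Omega$ with the following property. If $X\subseteq A$ is coset-free of type $(d,h)$, and $P\in\Selhat$ lies on $X$ modulo $h\mm$, then $P\in X(K)+N\Selhat$.
\end{theorem}

\begin{remark}
Linear growth in $h$ is optimal for every $A\ne0$. Fix a curve $C\subseteq A$ through $0$, and linear forms $\ell_0,\ell_1$ without common zero on $C$ such that $\ell_1(0)=0$. Given an effective divisor $\mathfrak n$, Riemann-Roch provides a nonsquare $s\in K$ of height at most $\deg\mathfrak n+O(1)$ such that $0$ lies on $X:=C\cap\{\ell_1^2=s\ell_0^2\}$ modulo $\mathfrak n$. But $X$ is finite and $X(K)=\emptyset$. So for large $d$, a modulus that works for all $X$ of type $(d,h)$ has degree at least $h-O(1)$.
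\end{remark}

\begin{remark}
Residue fields alone do not suffice, even if almost all places are used. This rules out a possibility raised at the end of \cite[\S3]{PV}. Let $K=\F_2(t)$, and embed the genus $2$ curve $X\colon y^2+y=x^5+tx^3$ in its Jacobian $A$ by the point at infinity. It is nonisotrivial, so $X(K)$ is finite \cite{Sa}. At each finite place it has good reduction of $2$-rank $0$, so $\#A(\F_v)$ is odd. The point $R=(\sqrt t,0)$ reduces into $X(\F_v)$, and $2R\in A(K)$. Hence the points $2^{n!}R\in A(K)$ converge in $\prod_v A(\F_v)$ to a point of $\prod_v X(\F_v)$ that does not come from $X(K)$.
\end{remark}

For the Brauer-Manin obstruction we obtain the following bound.

\begin{theorem}\label{T:Brauer}
Let $\Omega$ be the set of all places. For each $d$ there is an integer $n_0\ge1$ with the following property. Let $X\subseteq A$ be of type $(d,h)$, and suppose that $X$ is coset-free or that $\Sha(A)$ is finite. If $p^e\ge h$, and some point of $X(\A)$ is orthogonal to $(\Br X)[n_0p^e]$, then $X(K)\ne\emptyset$.
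\end{theorem}

The linear bounds come from an inequality of Liouville type in which the height of the approximating point does not appear. Let $\hh$ be a N\'eron-Tate height. Choose coordinates with $0=(1:0:\cdots:0)$, and for $Q=(x_l)\in A(\overline{K_v})$ let $\lambda_v(Q)=\min_{l\ge1}v(x_l)-\min_{l\ge0}v(x_l)$.

\begin{theorem}\label{T:Liouville}
Fix $d$, a place $v$, and an embedding $K^s\to\overline{K_v}$. There is a constant $C$ such that
\[ \lambda_v(P-R)\le C(\hh(R)+1) \]
for all $P\in A(K)$ and all $R\in A(K^s)$ of degree at most $d$ such that $nR\notin A(K)$ for all $n\ge1$.
\end{theorem}

Discarding the uniformity in Theorem~\ref{T:main} leads to the conjecture of Poonen and Voloch in the generality in which they stated it.

\begin{corollary}\label{C:PV}
Let $K$ be a function field in one variable with arbitrary constant field $k$. Let $\Omega$ be a cofinite set of places of $K/k$, or a set of density $1$ if $k$ is finite. Then $\overline{X(K)}=X(\A)\cap\overline{A(K)}$ for every closed subscheme $X$ of every abelian variety $A$ over $K$.
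\end{corollary}

\begin{remark}
Our proof is by contradiction and does not compute $\mm$. Removing ``coset-free'' from Theorem~\ref{T:Selmer} is equivalent to proving that $\Sha(A)$ has trivial divisible part: take $X=A$ for one direction, and use Theorem~\ref{T:main} for the other.
\end{remark}

\section{Abelian varieties}\label{S:abelian}

In this section $B$ is an abelian variety of dimension $g$ over $K$, projectively embedded with origin $(1:0:\cdots:0)$. The letter $E$ always denotes a power $p^e$.

We recall some facts from \cite[\S\S4--5]{PV}. The group $\Selhat(B)$ is profinite, its subgroups $N\Selhat(B)$ are open, and there is an exact sequence
\[ 0\to\widehat{B(K)}\to\Selhat(B)\to T\Sha(B)\to0, \]
where $\widehat{B(K)}=B(K)\otimes\hat\Z$ and $T\Sha(B)$ is torsion-free. So $\Selhat(B)_\tors=B(K)_\tors$, and restriction to a finite separable extension is injective on $\Selhat(B)$. The image of $P\in\Selhat(B)$ in $\Sel^n$ is represented by an $n$-covering $\psi\colon T\to B$, and $P_v\in\psi(T(K_v))$ for all $v$.

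\subsection{Horizontal points}

Fix $t\in K-K^p$. Call an extension $F$ of $K$ {\em admissible} if $\{t\}$ is a $p$-basis of $F$. The fields $K$ and $K_v$ are admissible, and so are separable algebraic extensions of admissible fields. Let $\tau\colon K\to K[[\epsilon]]$ be the Taylor expansion with $\tau(t)=t+\epsilon$.

Let $G_e=\Res_{K/K^E}B$ and $J_e=(G_e)_K$. For a $K$-algebra $F$ we have $J_e(F)=B(F[\epsilon]/\epsilon^E)$, where $K$ acts through $\tau$; we call these points {\em jets}. The groups $J_e$ are smooth and connected, and $J_0=B$. Truncation $J_{e+1}\to J_e$ is surjective with unipotent kernel. This kernel is killed by $p$, because $[p]$ factors through Frobenius. So $EG_e$ is an abelian variety of dimension $g$, and it contains every abelian subvariety of $G_e$. These varieties appear in \cite{BD}.

Let $B_e$ be the abelian variety over $K$ obtained from $EG_e$ through the isomorphism $K^E\to K$, $a^E\mapsto a$. Its Frobenius twist $\tilde B_e:=B_e^{(E)}$ is the subvariety $EJ_e$ of $J_e$. Composing relative Frobenius with truncation gives an isogeny
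\[ \phi_e\colon B_e\to\tilde B_e\to B \]
of degree at least $E^g$. Transitivity of Weil restriction gives $(B_e)_1=B_{e+1}$, compatibly with these isogenies.

If $F$ is admissible, then $B(F)=G_e(F^E)\subset J_e(F)$; write $j_e$ for this inclusion. On $F$-points, $\phi_e$ is the inclusion of $(EG_e)(F^E)$ in $G_e(F^E)$. So $\phi_e$ is injective on $B_e(F)$, and its image is the set of $Q\in B(F)$ with $j_eQ\in\tilde B_e$. We call such points {\em $E$-horizontal}. They form a group containing $EB(F)$. The notion does not depend on the admissible field $F$, and it is preserved by homomorphisms and by Galois conjugation.

\begin{lemma}\label{L:jets}
There are numbers $\rho_v\in(0,1]$, almost all equal to $1$, with the following property. Let $F\supseteq K$ be a field with an absolute value extending $|\cdot|_v$. Then for all $e$, each $s\in\tilde B_e(F)$ has a coordinate vector $\sum_{a<E}s_a\epsilon^a$ with $|s_0|=1$ and $|s_a|\le\rho_v^{-a}$.
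\end{lemma}

\begin{proof}
We may assume that $F$ is complete and algebraically closed. Write $s=Es'$. Since $E$ kills the kernel of $J_e\to B$, we may replace $s'$ by any jet with the same constant term. For almost all $v$, the map $\tau$ preserves $v$-integrality and the closure of $B$ is an abelian scheme at $v$. Then $s'$ can be chosen integral, by smoothness, and $\rho_v=1$ works.

For the other $v$, call a jet {\em small} if it has a coordinate vector with $|s_0|=1$ and $|s_a|\rho^a\le\eta$ for $a\ge1$. Here $\eta$ and $\rho$ are small positive numbers to be chosen. For $b\in K$ the series $\tau(b)$ converges $v$-adically near $0$, so $\tau(b)-b$ has Gauss norm $O(\rho)$ at radius $\rho$.

The map $[p]$ is given by finitely many tuples of forms $f(x_0^p,\dots,x_r^p)$. By the Nullstellensatz there is $c>0$ such that at each point $s_0$ of $B$ with $|s_0|=1$, one of these tuples has norm at least $c$. On a small jet through $s_0$, the value of that tuple has nonconstant part of Gauss norm $O(\eta^p+\rho)$. So $[p]$ preserves smallness if $\eta$ is small and $\rho$ is small in terms of $\eta$.

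Similarly, at each point of $B$ one of the Jacobian minors expressing smoothness has absolute value bounded below. Hensel's lemma then gives a small jet through each point, if $\rho$ is small enough. All these bounds are independent of $F$ and $e$. Choose $s'$ small; then $s$ is small.
\end{proof}

For $B$ with everywhere semistable reduction, let $\hF(B)$ be the degree of the Hodge bundle of its N\'eron model over $D$. Zarhin's finiteness theorem says that the $K$-isogeny class of $B$ contains only finitely many $K$-isomorphism classes of bounded $\hF$; see \cite[Chapters XI--XII]{MB} and \cite[\S3]{Ro}. R\"ossler \cite{Ro} and Yuan \cite{Yu} have bounded heights along other chains of isogenies.

\begin{proposition}\label{P:finite}
If $B$ is everywhere semistable, then the $B_e$ fall into finitely many $K$-isomorphism classes.
\end{proposition}

\begin{proof}
Semistability gives $\hF(\tilde B_e)=E\,\hF(B_e)$. So it suffices to prove
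\begin{equation}\label{E:step}
\hF(\tilde B_{e+1})-\hF(\tilde B_e)\le CE
\end{equation}
with $C$ independent of $e$. Truncation is an isogeny $\psi\colon\tilde B_{e+1}\to\tilde B_e$ whose kernel is unipotent of order $n\le p^{2g}$. It extends to a flat quasi-finite map of N\'eron models \cite[\S7.3]{BLR}. Let $\Lambda$ be the kernel of this map.

First we check that $\Lambda$ is finite over $D$. Over the completed maximal unramified extension of $K_v$, write the Raynaud uniformizations as $\tilde B_{e+1}=G'/Y'$ and $\tilde B_e=G/Y$. Then $\psi$ comes from an isogeny $G'\to G$, and $n=\deg(G'\to G)\,[Y:Y']$. Since $\ker\psi$ is unipotent, $G'\to G$ is an isomorphism on maximal tori. The component groups are the quotients of the cocharacter lattices by $Y'$ and $Y$ \cite[Chapter III]{FC}, so the map between them has kernel $Y/Y'$. Thus every fiber of $\Lambda$ has order $n$. A separated flat quasi-finite scheme of constant fiber rank is finite.

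The dualizing sheaf of $\Lambda/D$ is $\OO_\Lambda\otimes\mathcal M$, where $\mathcal M$ is the ratio of the determinants of the two Hodge bundles. So $\deg\mathcal M$ is the left side of \eqref{E:step}, and the trace map of duality gives a nonzero $\OO_D$-linear map $\OO_\Lambda\to\mathcal M^{-1}$.

Fix local parameters $z_1,\dots,z_g$ on $B$ at $0$. On jets $s$ with constant term $0$, write $z_l(s)=\sum_a c_{l,a}\epsilon^a$. The functions $c_{l,a}$ with $a<pE$ generate the $K$-algebra $\OO(\Lambda_K)$. We claim that there is an effective divisor $\dd=\sum d_vv$, independent of $e$, such that $c_{l,a}$ is a global section of $\OO_\Lambda(a\dd)$.

To prove this at $v$, embed the N\'eron model of $B$ over $\OO_{D,v}$ in a projective space, with zero section $(1:0:\cdots:0)$. One embedding of $B$ serves for almost all $v$. The functions $y_l=x_l/x_0$ are regular on the open set $x_0\ne0$. Its preimage $\mathcal U$ in the N\'eron model of $\tilde B_{e+1}$ contains $\Lambda$. The coefficient $y_{l,a}$ of $\epsilon^a$ in $y_l(s)$ is regular on $\mathcal U_K$. Apply Lemma~\ref{L:jets} to the generic point of $\tilde B_{e+1}$, with the absolute values given by the components of the special fiber of $\mathcal U$. Since $\mathcal U$ is normal, $\varpi^{ad_v}y_{l,a}$ is regular on $\mathcal U$, where $\varpi$ is a uniformizer and $|\varpi|^{d_v}\le\rho_v$. Finally, each $z_l$ is a fixed ratio of polynomials in $y$, with denominator nonzero at $0$. So on $\Lambda$ the same bound holds for $c_{l,a}$, after finitely many $d_v$ are increased. This proves the claim.

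The $n$-dimensional algebra $\OO(\Lambda_K)$ is spanned by the monomials of degree less than $n$ in the $c_{l,a}$. One of them maps to a nonzero global section of $\mathcal M^{-1}(npE\dd)$. Hence $\deg\mathcal M\le npE\deg\dd$, which gives \eqref{E:step}.
\end{proof}

In the situation of Proposition~\ref{P:finite}, choose representatives $B'$ of the isomorphism classes, and fix an isomorphism of each $B'_1$ with a representative. This identifies every $B_e$ with a representative. We use these identifications to define $\hh$ and $\lambda_v$ on $B_e$.

\begin{lemma}\label{L:Minkowski}
Suppose that $B$ is everywhere semistable and $K$-simple. There is a constant $C$ such that each $B_e$ has a self-isogeny $\alpha$ with $\hh(\alpha u)\le C\hh(\phi_eu)/E$ for all $u\in B_e(\Kbar)$.
\end{lemma}

\begin{proof}
Fix a representative $B'$ and an isogeny $\iota\colon B\to B'$, and suppose that $B_e=B'$. The ring $\mathcal E=\End B'$ is an order in a division algebra, say of rank $k$. Put $\beta=\iota\phi_e$. The lattice $\mathcal E\beta^{-1}$ contains $\mathcal E$ with index $(\deg\beta)^{k/2g}\ge E^{k/2}$. By Minkowski's theorem it has a nonzero element $\alpha\beta^{-1}$ of size $O(E^{-1/2})$ for a fixed norm on $\mathcal E\otimes\R$. Now use $\hh(fx)=O(\|f\|^2\hh(x))$ with $f=\alpha\beta^{-1}$ and $x=\beta u$.
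\end{proof}

\subsection{A Liouville inequality}

Let $L/K$ be a finite separable extension, of genus $g_L$. Call a family $Q=(Q_w)\in\prod_wB(L_w)$, indexed by all places of $L$, {\em coherent} if for every $E$ there is $a\in B(K^s)$ such that $Q_w\in a+EB(L_w^s)$ for all $w$ and all $L$-embeddings $K^s\to L_w^s$. If one $Q_w$ is $E$-horizontal, then so is $a$, and hence so is every $Q_w$; we then say that $Q$ is $E$-horizontal. Points of $B(L)$ are coherent. So are elements of $\Selhat(B)$: take $a\in\psi(T(K^s))$ for the corresponding $E$-covering.

The next lemma uses a Manin map, as \cite{BV} does in characteristic $0$.

\begin{lemma}\label{L:onestep}
Fix $B$, $d$ and $v$. There is a constant $C$ with the following property. Let $[L:K]\le d$, let $w\mid v$, and let $Q$ be coherent with $\lambda_w(Q)>C(g_L+1)$. Then $Q=\phi_1(u)$ for a coherent family $u$ on $B_1$, and
\[ p\lambda_w(u)\ge\lambda_w(Q)-C(g_L+1). \]
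\end{lemma}

\begin{proof}
The group $J_1/\tilde B_1$ is unipotent, hence affine. Choose finitely many functions on it that cut out the origin, and let $\mu$ be the pullback to $J_1$ of one of them. Take $a$ as above for $E=p$, and put $b=\mu(j_1a)\in K^s$. Every $L$-embedding $K^s\to L_{w'}^s$ sends $b$ to $\mu(j_1Q_{w'})$, so $b\in L$.

Let $\partial=d/dt$. On each standard chart, $\mu\circ j_1$ is a fixed polynomial over $K$ in the affine coordinates $y$ and their derivatives $\partial^ky$ for $k<p$. Put $\delta_{w'}=\max(0,w'(dt))$, so that $\sum\delta_{w'}\deg w'=O(g_L+1)$. The operator $\partial$ lowers $w'$ by at most $1+\delta_{w'}$, and it preserves $\OO_{w'}$ if $\delta_{w'}=0$. Using at each $w'$ a chart in which $Q_{w'}$ is integral, we find that the polar divisor of $b$ has degree $O(g_L+1)$.

At $w$ use the chart $x_0\ne0$, where the polynomial has no constant term. There all $\partial^ky$, and hence $b$, have valuation at least $\lambda_w(Q)-O(g_L+1)$. So $b=0$ if $C$ is large. This holds for each $\mu$, so $Q$ is $p$-horizontal, say $Q=\phi_1(u)$.

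The family $u$ is coherent, because $\phi_1$ is injective on $B_1(F)$ and $pEB(F)\subseteq\phi_1(EB_1(F))$ for admissible $F$. The $p$-th powers of the affine coordinates of $B_1$ are rational functions on $\tilde B_1\subset J_1$ that are regular and zero at the origin. Evaluating them at $j_1Q_w$ gives the last inequality.
\end{proof}

\begin{proposition}\label{P:Liouville}
Fix $B$, $d$, $v$ and an embedding $K^s\to\overline{K_v}$. There are $C$ and an integer $m\ge1$ such that the following hold for all $E$ and all $R\in B(K^s)$ of degree at most $d$.
\begin{enumerate}
\item[(a)] If $R$ is $E$-horizontal and $E>C\hh(R)$, then $R$ is torsion.
\item[(b)] If $P\in\Selhat(B)$ and $\lambda_v(P_v-R)>C(\hh(R)+E)$, then $m(P-R)$ is $E$-horizontal.
\end{enumerate}
\end{proposition}

\begin{proof}
A homomorphism preserves horizontality and lowers $\lambda_v$ by at most a constant. So after a finite separable extension and an isogeny, we may assume that $B$ is everywhere semistable and $K$-simple.

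(a) Write $R=\phi_e(u)$ with $u$ defined over $K(R)$. By Lemma~\ref{L:Minkowski}, $\hh(\alpha u)=O(\hh(R)/E)$. By Northcott's theorem, $\alpha u$ is torsion if $C$ is large.

(b) Let $m$ kill the finitely many torsion points of degree at most $d^2$. Let $L$ be the Galois closure of $K(mR)$, let $w$ be the place of $L$ given by the embedding, and put $Q=m(P-R)$. We claim that
\begin{equation}\label{E:genus}
p^e(g_L+1)=O(\hh(R)+p^e)\quad\text{whenever $Q$ is $p^e$-horizontal.}
\end{equation}
The class of $P$ in $B(K^s)/p^eB(K^s)$ is Galois-invariant, so $m(P-\sigma R)$ is $p^e$-horizontal for each $\sigma\in\Gal(K^s/K)$. Hence $m(R-\sigma R)=\phi_e(u_\sigma)$ with $u_\sigma\in B_e(L)$. The points $\alpha u_\sigma$ have height $O(\hh(R)/p^e)$.

These points generate $L$ over $K$. Indeed, an automorphism fixing them fixes all differences of conjugates of $R$ in $B(K^s)\otimes\Q$. It fixes the sum of the conjugates too, so it moves each conjugate by a torsion point, and $m$ kills that point. Castelnuovo's inequality for the genus of a compositum now gives \eqref{E:genus}.

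By Proposition~\ref{P:finite}, Lemma~\ref{L:onestep} holds with one constant $C_1$ for all the $B_e$. Suppose that it has been applied $e$ times, starting from $Q$. Then $Q=\phi_e(u_e)$ with $u_e$ coherent, and
\[ p^e\lambda_w(u_e)\ge\lambda_w(Q)-C_1(g_L+1)(1+p+\dots+p^{e-1}). \]
So it applies once more if $\lambda_w(Q)>2C_1p^e(g_L+1)$. By \eqref{E:genus}, our hypothesis guarantees this as long as $p^e<E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Liouville}]
If $\lambda_v(P-R)/(\hh(R)+1)$ is large, then by (b) the point $m(P-R)$ is $E$-horizontal with $E/(\hh(R)+1)$ large. So each $m(R-\sigma R)$ is $E$-horizontal, and it is torsion by (a). Thus a positive multiple of $R$ lies in $A(K)$.
\end{proof}

\subsection{Large sets of places}

Since $\Omega$ has density $1$, we can fix an increasing sequence $(n_\nu)$ tending to $0$ in $\hat\Z$ such that the proportion of places of degree $n_\nu$ lying in $\Omega$ tends to $1$. Let $L/K$ be finite and separable. Call a set of places of $L$ {\em large} if, for every finite Galois extension $M/L$, it contains $\gg q^{n_\nu}/n_\nu$ places with residue field of order $q^{n_\nu}$ that split completely in $M$, as $\nu\to\infty$.

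A large set of places of $K$ stays large when intersected with $\Omega$. A set of places of $K$ is large if and only if its preimage in $L$ is, since places of residue degree greater than $1$ over $K$ are too few to matter.

The following refines \cite[Proposition~3.1]{Cr}. The proof follows that one, and the cohomological step is due to Serre \cite{Se}.

\begin{lemma}\label{L:Kummer}
Let $u_1,\dots,u_s\in\Selhat(B)$ be nonzero. The set of places $v$ at which all the $u_{j,v}$ are nonzero is large.
\end{lemma}

\begin{proof}
If $u_j$ is torsion, then it lies in $B(K)$, so no $u_{j,v}$ vanishes. The same conclusion holds if $u_j$ has nonzero image in some $H^1(K^s,B[n])$, since a finite $K$-scheme with a $K_v$-point has a $K^s$-point. Discard these $u_j$.

Let $G=\Gal(K^s/K)$ and $V_\ell=\Q\otimes\varprojlim B(K^s)[\ell^k]$, where $\ell=p$ is allowed. As $\Selhat(B)_\tors$ is finite, each remaining $u_j$ has an $\ell_j$-primary component of infinite order for some prime $\ell_j$. By inflation-restriction, this component defines a nonzero class $c_j\in H^1(G,V_{\ell_j})$. Given $M$, let $G'\subseteq G$ be the subgroup fixing $M$, $\overline{\F}_q$ and all the $B(K^s)[\ell_j^\infty]$.

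We claim that $c_j$ is nonzero on $G'$. Suppose not, and drop the index $j$. Let $\overline G$ be the image of $G$ in $\Z_\ell\times\GL(V_\ell)$, the first factor coming from the constant field. The kernel of $G/G'\to\overline G$ has an open subgroup of order prime to $\ell$, so $c$ is a cocycle on the $\ell$-adic Lie group $\overline G$. Let $\varphi$ be a Frobenius element at a place of good reduction where the $p$-rank does not drop. Its eigenvalues on $V_\ell$ are Weil numbers of weight $1$, so those on the Lie algebra of $\overline G$ have weight $0$. Changing $c$ by a coboundary, we may assume $c(\varphi)=0$. Then $c(\varphi x\varphi^{-1})=\varphi c(x)$, so the derivative of $c$ is $\varphi$-equivariant, and hence zero. Thus $c$ vanishes on an open subgroup, and its class is zero. This contradiction proves the claim.

Each $c_j|_{G'}$ is therefore a continuous homomorphism whose kernel has infinite index. Choose $\sigma\in G'$ outside all these kernels, and $k$ such that each $c_j(\sigma)$ is nonzero in $B(K^s)[\ell_j^k]$. If the Frobenius at $v$ agrees with $\sigma$ on a sufficiently large finite Galois extension, then $v$ splits in $M$ and $u_{j,v}\notin\ell_j^kB(K_v)$ for all $j$. Since $\sigma$ fixes $\overline{\F}_q$, the Chebotarev theorem gives $\gg q^{n_\nu}/n_\nu$ such places of degree $n_\nu$.
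\end{proof}

\section{Constant abelian varieties}\label{S:constant}

In this section $A$ is the base extension of an abelian variety $A_0$ over $\F_q$, and $\pi$ is its Frobenius endomorphism. We identify points of $A(K)$ with morphisms $D\to A_0$. The second step of the proof below is an auxiliary section argument, in the spirit of the gcd estimates of \cite{CZ}.

\begin{proposition}\label{P:constant}
Let $\Gamma\subseteq A(K)$ be a subgroup with $\pi\Gamma\subseteq\Gamma$, and let $P\in\hat\Gamma:=\Gamma\otimes\hat\Z$. Let $Y$ be a closed $K$-subscheme of $A$ such that $P_v\in Y(K_v)$ for a large set of places $v$. Then for each $N$ there are $R\in Y(\Kbar)$ and $a\ge0$ with $\pi^aR\in\Gamma$ and $\pi^aR-\pi^aP\in N\hat\Gamma$.
\end{proposition}

\begin{proof}
Let $\cL$ be a symmetric very ample line bundle on $A_0$, and write $|\gamma|^2$ for the corresponding N\'eron-Tate height, so that $|\pi\gamma|^2=q|\gamma|^2$. Let $n$ run through the $n_\nu$; we pass to subsequences freely. Choose $P_n\in\Gamma$ congruent to $P$ modulo $(\pi^n-1)\hat\Gamma$ such that $(\pi^n-1)^{-1}P_n$ lies in a fixed compact subset of $\Gamma_\R$. We may assume that these vectors converge to some $\theta$. Then for $\gamma\in\Gamma_\Q$,
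\begin{equation}\label{E:height}
|P_n-(\pi^n-1)\gamma|^2=(|\theta-\gamma|^2+o(1))q^n.
\end{equation}

Let $x\in D(K)$ be the identity of $D$, and let $y_n\in D(K)$ be its $q^n$-Frobenius. Call a sequence {\em generic} in a variety if every subsequence is Zariski dense. We may assume that $(y_n,P_n)$ is generic in a geometrically integral subvariety $Z\subseteq D_K\times A$. It dominates $D_K$; write $\dim Z=k+1$.

For $\gamma=b/m$ with $b\in\Gamma$ and $m\ge1$, define $f_{b,m}\colon D_K\times A\to A$ by $(y,z)\mapsto mz-b(y)+b(x)$. The nef $\Q$-line bundle $M_\gamma=m^{-2}f_{b,m}^*\cL$ depends only on $\gamma$, and its height at $(y_n,P_n)$ is given by \eqref{E:height}. Let $\Phi$ be the pullback of a $\Q$-divisor of degree $1$ on $D$. Its height at $(y_n,P_n)$ is $q^n$.

\smallskip
{\em Step 1: replacing $Z$ by a product.} Let $I(\gamma)=(M_\gamma^{k+1}\cdot Z)\ge0$. On $\ell$-adic $H^1$, the map $m^{-1}f_{b,m}^*$ is an affine function of $\gamma$ whose linear part takes values in $H^1(D)$. A product of three classes from $H^1(D)$ is zero. So $I$ is a polynomial of degree at most $2$, and it has rational coefficients.

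The number $\Delta=(M_\gamma^k\cdot\Phi\cdot Z)$ is the degree of a fiber of $Z$, so it does not depend on $\gamma$. By Siu's inequality, $M_\gamma-\eta\Phi$ is big on $Z$ for rational $\eta\ge0$ with $(k+1)\Delta\eta<I(\gamma)$. Its height is then bounded below on our generic sequence, so $\eta\le|\theta-\gamma|^2$. Hence $I(\gamma)\le(k+1)\Delta|\theta-\gamma|^2$, and $I(\theta)=0$. The points where $I$ is minimal are the solutions of a rational linear system. So $I(\beta)=0$ for some $\beta=b/m\in\Gamma_\Q$, which means that $\dim f_{b,m}(Z)\le k$.

Choose $\tilde\beta\in A(\Kbar)$ with $m\tilde\beta=b$, let $K_1=K(\tilde\beta)$, and put
\[ R_n=P_n-(\pi^n-1)\tilde\beta\in A(K_1). \]
Then $mR_n=f_{b,m}(y_n,P_n)$. So we may assume that $R_n$ is generic in a geometrically integral $K_1$-subvariety $Z_0$ of dimension at most $k$. The map $(y,z)\mapsto(y,f_{b,m}(y,z))$ is finite, so no subsequence of $(y_n,R_n)$ lies in a closed set of dimension at most $k$. Hence $\dim Z_0=k$, and $(y_n,R_n)$ is generic in $D\times Z_0$.

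\smallskip
{\em Step 2: $Z_0$ is contained in $Y$.} If not, some section $s$ of a power $\cL^{d}$ vanishes on $Y$ but not on $Z_0$. Let $W=\{x\}\times(Z_0\cap\{s=0\})$. By largeness, there are $\gg q^n/n$ places $v$ of degree $n$ with $P_v\in Y(K_v)$ that lie under a place $w$ of $K_1$ with the same residue field. Modulo $w$ we have $y_n\equiv x$ and $R_n\equiv P_n\equiv P$, so $(y_n,R_n)$ reduces into $W$. If $k=0$, then $W$ is empty, and this is impossible for large $n$.

Suppose $k\ge1$, and let $\mathcal I$ be the ideal of $W$ in $D\times Z_0$. Take $\gamma\in\Gamma_\Q$, a rational number $\eta\in(0,1/d)$, and an integer $c\ge1$. The bundle $M=M_\gamma+c\eta^2\Phi$ is ample on $D\times Z_0$, with top self-intersection at least $c\eta^2$. Its restriction to $W$ is $\cL$. Since $W$ is a complete intersection of codimension $2$, we have $\mathcal I^j/\mathcal I^{j+1}\cong\bigoplus_{i=0}^j\cL^{-id}|_W$. So for large and divisible $l$, lying in $\mathcal I^{\eta l}$ imposes at most $c_0\eta^2l^{k+1}$ linear conditions on sections of $lM$, where $c_0$ depends only on $W$. Fix $c>(k+1)!\,c_0$. Then some $lM$ has a nonzero section in $\mathcal I^{\eta l}$.

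This section is nonzero at $(y_n,R_n)$ for large $n$, and it vanishes there to order at least $\eta l$ at each of the places $w$ above. Comparing with the height of $(y_n,R_n)$ gives
\[ |\theta-\beta-\gamma|^2+c\eta^2\ge\delta\eta, \]
with $\delta>0$ independent of $\gamma$ and $\eta$. This is false when $\eta<\delta/c$ and $\gamma$ is close to $\theta-\beta$.

\smallskip
{\em Step 3: the congruence.} The ring $\Z[\pi]/(mN)$ is finite. So there is an $a$ such that $\pi^a(\pi^n-1)=mN\rho_n$ with $\rho_n\in\Z[\pi]$, for all large $n$ in our sequence. Then $\pi^aR_n=\pi^aP_n-N\rho_nb$ lies in $\Gamma$, and $\pi^a(P_n-P)\in N\hat\Gamma$. Take $R=R_n$.
\end{proof}

\section{Subvarieties of abelian varieties}\label{S:sub}

We prove Theorems \ref{T:main} and~\ref{T:Selmer} together. For the first (case 1), put $\Sigma(A)=\widehat{A(K)}$; this group maps onto $\overline{A(K)}$. For the second (case 2), put $\Sigma(A)=\Selhat(A)$.

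\subsection{Passage to a limit}

Enumerate $\Omega=\{v_1,v_2,\dots\}$, and suppose that the theorem fails for $(d,N)$. For each $i$ there are then $X_i$ of type $(d,h_i)$, coset-free in case 2, and $P_i\in\Sigma(A)$ lying on $X_i$ modulo $i^2h_i(v_1+\dots+v_i)$, with $P_i\notin X_i(K)+N\Sigma(A)$. Put $H_i=ih_i$. Fix a nonprincipal ultrafilter on the indices. Limits in $i$, and the words ``almost all $i$'', refer to it.

In the ultrapower of $K$, let $\cK$ be the subfield of sequences of height $O(H_i)$. The sequences in $K^s$ of bounded degree and height $O(H_i)$ form a separable closure $\cK^s$ of $\cK$. A subscheme $Y\subseteq A_{\cK^s}$ is represented by a sequence of subschemes $Y_i$. Inclusions, images, preimages and Galois conjugates can be computed termwise for almost all $i$.

In the ultrapower of $K_v$, the sequences with $v(a_i)\ge-O(H_i)$ form a valuation ring. Its maximal ideal consists of those with $v(a_i)/H_i\to\infty$. Let $\cK_v$ be its residue field, and define $\overline{\cK}_v$ in the same way from $\overline{K_v}$. Fix embeddings $K^s\to\overline{K_v}$. A nonzero element $(a_i)$ of $\cK^s$ satisfies $|v(a_i)|=O(H_i)$, so we get inclusions $\cK\subset\cK_v$ and $\cK^s\subset\overline{\cK}_v$.

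Write $a\in K_v$ as $\sum_{l<E}t^la_l^E$. There are constants $c_v$, independent of $a$ and $E$, such that
\begin{equation}\label{E:Cartier}
v(a_l)\ge v(a)/E-c_v.
\end{equation}
Moreover, for $v$ outside a fixed finite set, the $a_l$ are integral when $a$ is. For $E=p$ this holds because $\OO_v$ and $\bigoplus_l t^l\OO_v^p$ are $\OO_v^p$-lattices in $K_v$ that are equal for almost all $v$. The general case follows by iteration. In particular $\cK_v$ is admissible. So is $\cK$, as one sees by first clearing denominators, with a $p$-th power, away from one place.

A sequence $(P_i)$ in $\Sigma(A)$ specializes to a point $\bP_v\in A(\cK_v)$ for each $v$. Specialization on projective varieties commutes with morphisms defined over $\cK^s$. After redundant equations are dropped, our $X_i$ define a subscheme $X\subseteq A_\cK$, and $\bP_v\in X(\cK_v)$ for all $v\in\Omega$. So the following proposition gives the required contradiction.

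\begin{proposition}\label{P:limit}
Let $A$ be any abelian variety over $K$. Let $X\subseteq A_\cK$ be closed, with the $X_i$ coset-free in case 2. Let $P_i\in\Sigma(A)$ satisfy $\bP_v\in X(\cK_v)$ for all $v\in\Omega$. Then for each $N$ we have $P_i\in X_i(K)+N\Sigma(A)$ for almost all $i$.
\end{proposition}

We first show that $A$ may be replaced by an isogenous variety $B$. Let $\iota\colon B\to A$ and $\iota'\colon A\to B$ be isogenies with $\iota\iota'=m$, and assume the proposition for $B$. We have $P_i\in A(K)+m\Sigma(A)$ for almost all $i$. This is clear in case 1. In case 2, the proposition for $\iota'(X)$ and $m^2$ gives $mP_i\in A(K)+m^2\Sigma(A)$, and we can cancel $m$ in the torsion-free group $T\Sha(A)$. So $P_i=\gamma+\iota P_i^*$, with $P_i^*\in\Sigma(B)$ and a fixed $\gamma\in A(K)$. Now apply the proposition to $\iota^{-1}(X-\gamma)$ and $(P_i^*)$.

We may therefore assume that $A=A'\times A''$, where $A'_\Kbar$ is isogenous to a variety defined over $\overline{\F}_q$, and $A''_\Kbar$ has no nonzero isotrivial quotient. Write $P_i=(P_i',P_i'')$. Constant abelian varieties have finite $\Sha$ \cite{Mi68}, so $T\Sha(A')=0$, and $\Sigma(A')=\widehat{A'(K)}$ in both cases.

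\subsection{The isotrivial factor}

Here we divide by a power of Frobenius to reach a finite set of subschemes. Splitting equations along a $p$-basis in this way is the device of \cite{De} and \cite{BGM}.

\begin{lemma}\label{L:isotrivial}
Let $Y\subseteq A'_\cK$ be closed, and suppose that $\bP'_v\in Y(\cK_v)$ for a large set of places $v$. Then $P_i'\in Y_i(K)+N\widehat{A'(K)}$ for almost all $i$.
\end{lemma}

\begin{proof}
Over a finite Galois extension $L/K$ there is an isogeny $\iota\colon B\to A'_L$ with $B$ constant. Let $\pi$ be the Frobenius of $B$ over the constant field of $L$. Homomorphisms between constant abelian varieties over $L$ are constant, so they commute with Frobenius. Hence $\iota\pi\iota^{-1}$ is $\Gal(L/K)$-invariant, and it preserves $A'(K)_\Q$. So a suitable multiple $\Gamma$ of the group $\{\gamma\in B(L):\iota\gamma\in A'(K)_\Q\}$ is $\pi$-stable, and $\iota\Gamma$ is a subgroup of finite index in $A'(K)$.

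Translate by a point of $A'(K)$, pull back by $\iota$, and rename $L$ as $K$. We may then assume that $A'$ is constant, embedded over $\F_q$, and that $P_i'\in\hat\Gamma$ for a $\pi$-stable group $\Gamma$. We must find a point of $Y_i\cap\Gamma$ in $P_i'+N\hat\Gamma$.

Choose $k_i$ such that $E_i:=q^{k_i}$ lies in $[H_i,qH_i)$; then $k_i\to\infty$. Write $P_i'=\gamma_i+\pi^{k_i}Q_i$ with $Q_i\in\hat\Gamma$ and $\gamma_i\in\Gamma$, where $\pi^{-k_i}\gamma_i$ is bounded in $\Gamma_\R$. Then $\hh(\gamma_i)=O(H_i)$, so $\gamma=(\gamma_i)$ lies in $A'(\cK)$. Fix a place $\infty$. By Riemann-Roch, $Y-\gamma$ is defined by finitely many forms $(f_i)$ whose coefficients are regular outside $\infty$ and have poles of order $O(H_i)$ at $\infty$. Expanding the coefficients in the $p$-basis gives forms $g_{i,l}$ with
\begin{equation}\label{E:split}
f_i(\pi^{k_i}z)=\sum_{l<E_i}t^l\,g_{i,l}(z)^{E_i}.
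\end{equation}
By \eqref{E:Cartier} and the integrality statement after it, the polar divisors of the coefficients of the $g_{i,l}$ are bounded by one fixed divisor. So these forms lie in a finite set, and for almost all $i$ they make up the same set of forms. Let $Y^*\subseteq A'$ be the subscheme that they define.

For $v$ in our large set, \eqref{E:Cartier} and \eqref{E:split} give $\min_lv(g_{i,l}(Q_{i,v}))\to\infty$. So the limit $Q=\lim Q_i\in\hat\Gamma$ satisfies $Q_v\in Y^*(K_v)$. Let $R$ and $a$ be given by Proposition~\ref{P:constant} for $Y^*$ and $Q$. By \eqref{E:split}, the point $\gamma_i+\pi^{k_i}R$ lies on $Y_i$. For almost all $i$ we have $k_i\ge a$ and $Q_i-Q\in N\hat\Gamma$. Then this point lies in $\Gamma$ and in $P_i'+N\hat\Gamma$.
\end{proof}

\subsection{The Mordell-Lang theorem}

We use the Mordell-Lang theorem in the form in which Hrushovski proves it. The proof of \cite[Theorem~1.1]{Hr} in \cite[\S5]{Hr} first reduces to the statement below, and then establishes it. That reduction is also described in \cite[\S4.2]{BBP}.

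\begin{lemma}[Hrushovski]\label{L:Hrushovski}
Let $F$ be a sufficiently saturated separably closed field with $[F:F^p]=p$, and let $F^{p^\infty}=\bigcap_eF^{p^e}$. Let $Z$ be an irreducible subvariety of an abelian variety $A$ over $F$ that meets a coset of $\bigcap_ep^eA(F)$ in a Zariski dense set. Then $Z_{\overline F}$ is a translate of $f^{-1}(Z_0)_{\mathrm{red}}$. Here $f$ is a homomorphism from an abelian subvariety of $A_{\overline F}$ to an abelian variety defined over $F^{p^\infty}$, and $Z_0$ is a subvariety defined over $F^{p^\infty}$.
\end{lemma}

\begin{lemma}\label{L:products}
There is a finite $\Gal(\cK^s/\cK)$-stable family of subvarieties $Y_j\times C_j$ of $X_{\cK^s}$ such that each $\bP_v$, for $v\in\Omega$, lies on one of them. Here $Y_j\subseteq A'_{\cK^s}$, and $C_j$ is the translate of an abelian subvariety $S_j\subseteq A''_{K^s}$ by a point of $A''(\cK^s)$.
\end{lemma}

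\begin{proof}
For each $e$, almost all $P_i$ have the same image in $\Sel^{p^e}$. Represent it by $\psi\colon T\to A$, and choose $a_e\in\psi(T(K^s))$. The cosets $a_e+p^eA(\cK^s)=\psi(T(\cK^s))$ are nested and Galois-stable. Let $Z_e$ be the Zariski closure of the intersection of this coset with $X$. The $Z_e$ decrease, so they equal some $Z$ for large $e$.

Let $F_v$ be a separable closure of $\cK^s\cK_v$. Since $\bP_v\in\psi(T(\cK_v))$, we have $\bP_v=a_e+p^eb$ with $b\in A(F_v)$. Both $F_v$ and $\cK^s$ are admissible, so $F_v/\cK^s$ is separable. Hence the $\cK^s$-points are dense in the locus of $b$ over $\cK^s$. The map $z\mapsto a_e+p^ez$ sends these points into $Z_e$. So $\bP_v$ lies on $Z$.

Each irreducible component of $Z$ meets every $a_e+p^eA(\cK^s)$ in a dense set. So in a sufficiently saturated elementary extension $F$ of $\cK^s$, it satisfies the hypothesis of Lemma~\ref{L:Hrushovski}. Since $A'$ and $A''$ have no common geometric isogeny factor, the domain of $f$ is a product $S'\times S$ with $S'\subseteq A'$ and $S\subseteq A''$. Like every abelian subvariety of $A''$, the factor $S$ is defined over $K^s$. By \cite[\S3.2]{PV}, no nonzero quotient of $A''_{\overline F}$ is defined over $F^{p^\infty}$. So $f(S)=0$, and the component has the required form. Take the family of all components of $Z$.
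\end{proof}

\subsection{End of proof of Theorems \ref{T:main} and~\ref{T:Selmer}}

It remains to prove Proposition~\ref{P:limit} for $A=A'\times A''$. Let $f_j\colon A''\to A''/S_j$ be the quotient map, and let $c_j=(c_{j,i})$ be the point $f_j(C_j)$.

Call a sequence $(Q_i)$ of coherent families {\em negligible} if there are $m\ge1$ and powers $E_i$ of $p$, with $E_i/H_i\to\infty$, such that $mQ_i$ is $E_i$-horizontal for almost all $i$. By Proposition~\ref{P:Liouville}(a), a negligible sequence that represents a $\cK^s$-point is torsion for almost all $i$.

\smallskip
{\em Step 1: a common field of definition.} If $\bP_v$ lies on $Y_j\times C_j$, then $\lambda_v(f_jP_i''-c_{j,i})/H_i\to\infty$. So $(f_jP_i''-c_{j,i})$ is negligible, by Proposition~\ref{P:Liouville}(b) over a finite separable extension $K_j$ that defines $S_j$. Discard all $j$ for which this sequence is not negligible. The remaining family is still Galois-stable, and it still contains every $\bP_v$ with $v\in\Omega$.

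For a remaining $j$ and any $\sigma_i\in\Gal(K^s/K_j)$, the sequence $(c_{j,i}-\sigma_ic_{j,i})$ is negligible. So it is torsion for almost all $i$. These torsion points have bounded degree, so a fixed positive multiple of $c_{j,i}$ is $K_j$-rational. By the Mordell-Weil theorem there is one finite Galois extension $L/K$ over which all $S_j$ and all $c_{j,i}$ are defined, for almost all $i$.

\smallskip
{\em Step 2: the point in $A'$.} Let $u_j=\lim_i(f_jP_i''-c_{j,i})$, taken in the compact group $\Selhat$ of $A''/S_j$ over $L$. The set $J=\{j:u_j=0\}$ is Galois-stable. Apply Lemma~\ref{L:Kummer} over $L$ to the product of the $A''/S_j$. The places $w$ of $L$ with $u_{j,w}\ne0$ for all $j\notin J$ form a large Galois-stable set. So the places $v\in\Omega$ below them form a large set.

For such a $v$, the point $\bP_v$ can lie on $Y_j\times C_j$ only if $j\in J$. Hence $\bP_v'$ lies on $Y:=\bigcup_{j\in J}Y_j$, which is defined over $\cK$. In particular $J\ne\emptyset$. By Lemma~\ref{L:isotrivial}, for almost all $i$ there is $R_i'\in Y_i(K)$ congruent to $P_i'$ modulo $N\Sigma(A')$.

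\smallskip
{\em Step 3: the point in $A''$.} The group $\Gal(L/K)$ permutes the distinct cosets $C_j$ with $j\in J$. So the product over these cosets of the $A''/S_j$ descends to an abelian variety $B$ over $K$. The maps $f_j$ descend to $f\colon A''\to B$, and the points $c_{j,i}$ to $c_i\in B(K)$. The sequence $(fP_i''-c_i)$ is negligible, and it tends to $0$ in $\Selhat(B)$. Let $\bar c_i$ be the image of $c_i$ in $B/f(A'')$. Then $(\bar c_i)$ is negligible, so $\bar c_i$ is torsion for almost all $i$.

We claim that for almost all $i$ there is $R_i''\in A''(K)$ with $fR_i''=c_i$ and $R_i''-P_i''\in N\Sigma(A'')$.

In case 1, let $G=B(K)/Nf(A''(K))$ and $N'=N\cdot\#G_\tors$. Choose $a_i\in A''(K)$ congruent to $P_i''$ modulo $N'$. For almost all $i$, the point $c_i-fa_i$ lies in $B(K)\cap N'\Selhat(B)=N'B(K)$. Its class in $G$ is torsion, by Poincar\'e reducibility and because $\bar c_i$ is torsion. But $N'G$ is torsion-free, so this class is zero. Hence $c_i=f(a_i+Nb_i)$ for some $b_i\in A''(K)$, as claimed.

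In case 2, the $X_i$ are coset-free, so every $S_j$ is zero. Over $L$, the map $f$ is therefore a diagonal embedding. The points $\bar c_i$ lie in a finite group and tend to $0$, so they vanish for almost all $i$. Hence $c_i=fR_i''$ with $R_i''\in A''(K)$, and $P_i''-R_i''\to0$. This proves the claim.

The point $R_i''$ lies on $C_{j,i}$ for every $j\in J$, and $R_i'$ lies on $Y_{j,i}$ for some $j\in J$. So $(R_i',R_i'')$ is a point of $X_i(K)$ congruent to $P_i$ modulo $N\Sigma(A)$. This proves Proposition~\ref{P:limit}, and with it Theorems \ref{T:main} and~\ref{T:Selmer}. \qed

\section{The Brauer-Manin obstruction}

In this section $\Omega$ is the set of all places. Let $H=H^1(K,A^\vee)$ and $\Sha=\Sha(A^\vee)$. The sum of the local Tate pairings is a pairing $A(\A)\times H\to\Q/\Z$. Its right kernel is $\Sha$, by local duality, and its left kernel is $\Selhat$ \cite{GT}. It agrees with the Brauer-Manin pairing through a homomorphism $H\to\Br A/\Br K$ \cite[\S4]{PV}. The origin of $A$ lifts this to a homomorphism $H\to\Br A$.

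\begin{proof}[Proof of Theorem~\ref{T:Brauer}]
Let $\mm$ satisfy both Theorems \ref{T:main} and~\ref{T:Selmer} with $N=1$. On the formal group of the N\'eron model, $[p]$ multiplies valuations by at least $p$. So there is $n_1\ge1$ such that, for all $e$, two points of $A(\A)$ that differ by an element of $n_1p^eA(\A)$ are congruent in $\PP^r$ modulo $p^e\mm$. Put $n=n_1p^e$.

Each $\Sha[\ell]$ is finite \cite{Mi70}. So the part of $\Sha/\Sha_{\mathrm{div}}$ at the primes dividing $n_1p$ is finite; let $n_2$ be its order. Every element of $(H/\Sha)[n]$ then lifts to $H[n_2n]$. Put $n_0=n_1n_2$.

A point of $X(\A)$ orthogonal to $(\Br X)[n_0p^e]$ is therefore orthogonal to $(H/\Sha)[n]$. By Pontryagin duality it lies in $\Selhat+nA(\A)$. So some element of $\Selhat$ lies on $X$ modulo $p^e\mm$, and hence modulo $h\mm$. If $X$ is coset-free, apply Theorem~\ref{T:Selmer}. If $\Sha(A)$ is finite, then $\Selhat=\widehat{A(K)}$, and we apply Theorem~\ref{T:main}.
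\end{proof}

\section{Other constant fields}\label{S:other}

\begin{proof}[Proof of Corollary~\ref{C:PV}]
One inclusion is clear. For the other, let $P\in X(\A)\cap\overline{A(K)}$. In characteristic $0$ the result is \cite[Theorem~A]{PV}. For finite $k$ it follows from Theorem~\ref{T:main}, since every neighborhood of $0$ in $\overline{A(K)}$ contains some $N\overline{A(K)}$.

Suppose that $k$ is infinite of characteristic $p$. Let $\Gamma\subseteq A(K)$ be the kernel of reduction at a place of good reduction in $\Omega$. It is open, and it is finitely generated by the Lang-N\'eron theorem. After a translation we may assume that $P\in\overline\Gamma$.

If $k$ is algebraic over $\F_p$, then $A$, $X$ and $\Gamma$ are defined over a global field $K_0$ with $K=K_0k$. The point $P$ comes from an adelic point over $K_0$, indexed by the places below $\Omega$, that lies in the closure of $\Gamma$. By the case of finite constant field, it is a limit of points of $X(K_0)$.

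Otherwise we show that reduction at finitely many places of $\Omega$ is injective on $\Gamma$. For this we may assume that $k$ is algebraically closed. Then $A$ and $\Gamma$ are defined over a finite separable extension $K_0$ of $k_0(t)$ with $K=K_0k$, where $k_0\subset k$ is finitely generated and infinite, hence Hilbertian. Apply N\'eron's specialization theorem \cite[Chapter~9, \S6]{La} to $\Res_{K_0/k_0(t)}A$. It gives infinitely many $a\in k_0$ such that reduction at the places above $t=a$ is injective on $\Gamma$. For all but finitely many $a$, these places lie in $\Omega$. So $\Gamma$ is discrete, hence closed, and $P\in\Gamma\cap X(\A)\subseteq X(K)$.
\end{proof}

\end{document}
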